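\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Gb}{\overline G}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cd}{cd}
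\DeclareMathOperator{\Ind}{Ind}

\begin{document}

\title{Finitely presented pro-$p$ groups that determine number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field containing the $p$-th roots of unity, and $S$ a finite set of places containing those above $p$ and $\infty$. The Galois group of the maximal pro-$p$ extension of $K$ unramified outside $S$ is finitely presented. We prove that it determines $K$ as soon as $S$ contains the primes above $10^4$ rational primes that split completely in $K(\mu_{p^3})$, and that it determines the ring of $S$-integers for all sufficiently large $S$. For a cofinal family of finite sets $S$, every isomorphism onto another such group comes from a unique field isomorphism. Earlier forms of the Neukirch--Uchida theorem required infinite sets of primes. In particular, every number field is determined by a finitely presented pro-$2$ group. All results are unconditional.
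\end{abstract}

\maketitle

\section{Introduction}

A basic question about the Galois groups attached to a number field is how small such a group can be while still determining the field. By the theorem of Neukirch and Uchida (see \cite{Neu}, \cite{Uch}), the absolute Galois group determines it. So do the maximal $3$-step solvable quotient \cite{ST} and the maximal tame quotient \cite{KS}, whereas the maximal $2$-step nilpotent quotient does not \cite{KP}. None of these groups is finitely generated.

Finitely generated groups arise when one both restricts the ramification and fixes a prime $p$. For a finite set $S$ of places of a number field $K$, let $K_S$ denote the maximal \emph{pro-$p$} extension of $K$ unramified outside $S$, and put $G_{K,S}(p)=\Gal(K_S/K)$. This is a finitely presented pro-$p$ group.

\begin{prob}\label{main.prob}
Does $G_{K,S}(p)$ determine $K$ when the finite set $S$ is large enough? Are the isomorphisms between such groups induced by field isomorphisms?
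\end{prob}

The two restrictions have been studied separately. For the full Galois group with restricted ramification, Ivanov \cite{Iv2} and Shimizu \cite{Sh1}, \cite{Sh2} obtained analogues of the Neukirch--Uchida theorem under density assumptions on $S$. For finite $S$, Ivanov \cite{Iv1} showed that decomposition groups are preserved, provided that the cyclotomic character is preserved or that certain Tate--Shafarevich groups are finite.

In the pro-$p$ direction, the strongest result we know is the recent theorem of Shimizu \cite{Sh3}, which allows ramification at all primes. Assuming the weak $p$-adic Schanuel conjecture, of which OpenAI has announced a proof, he obtains the Neukirch--Uchida theorem for maximal pro-$p$ quotients when $p=2$ or one of the fields has a complex place. He also announces an unconditional proof for fields containing $\mu_p$.

In this paper we treat both restrictions at once. We assume neither Schanuel's nor Leopoldt's conjecture.

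\begin{defn}
A \emph{$p$-pair} $(K,S)$ consists of a number field $K\supseteq\mu_p$ and a finite set $S$ of places of $K$ containing those above $p$ and $\infty$. We call $S$ \emph{large} if it contains all the primes above a set $\cP$ of $10^4$ rational primes that split completely in $K(\mu_{p^3})$.
\end{defn}

\begin{thm}\label{field.thm}
Let $(K,S)$ and $(L,T)$ be $p$-pairs with $G_{K,S}(p)\cong G_{L,T}(p)$, and assume that $S$ is large. Then $K\cong L$. If moreover every ray class of $K$ modulo $\prod_{\ell\in\cP}\ell$ contains two primes of $S$, then some isomorphism $K\to L$ carries $S$ onto $T$.
\end{thm}

Both conditions hold for every sufficiently large finite $S$, and no size condition is imposed on $T$. Some lower bound on $S$ is necessary (see Example \ref{small.exam}), but we have not tried to optimize the number $10^4$. For suitable $S$ we also describe all isomorphisms:

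\begin{thm}\label{rigid.thm}
Let $K\supseteq\mu_p$ be a number field. Every finite set of places of $K$ is contained in a finite set $S$ with the following property. For every $p$-pair $(L,T)$ and every isomorphism $\sigma\colon G_{K,S}(p)\to G_{L,T}(p)$ there is a unique field isomorphism $\varphi\colon K_S\to L_T$ with $\varphi(K)=L$ and $\sigma(g)=\varphi g\varphi^{-1}$ for all $g$. Moreover, $\varphi(S)=T$.
\end{thm}

Thus for $K\supseteq\mu_p$ the first question of Problem \ref{main.prob} has a positive answer, and the second has a positive answer for a cofinal family of sets $S$. We do not prove the second for all sufficiently large $S$.

For $p=2$ there is no condition on $K$. A finitely generated profinite group is determined by its finite quotients (see \cite[\S16.10]{FJ}), so Theorem \ref{field.thm} gives:

\begin{cor}
Let $(K,S)$ and $(L,T)$ be $2$-pairs with $S$ large. If the same finite $2$-groups occur as Galois groups over $K$ unramified outside $S$ and over $L$ unramified outside $T$, then $K\cong L$.
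\end{cor}

In Section \ref{local.sec} we show that isomorphisms preserve decomposition groups. The model for this step is Johannson's theorem that homotopy equivalences of acylindrical $3$-manifolds preserve the boundary \cite{Joh}. Theorem \ref{field.thm} is proved in Section \ref{field.sec}. Both sections rest on a transcendence theorem of Waldschmidt, which was applied to primes in $\Z_p$-extensions by Emsalem \cite{Ems}. The comparison of Frobenius elements through $p$-adic logarithms appears in \cite{Sh3}, where it is credited to Takahashi. Here only finitely many primes are available, and we make up for this by passing to extensions in which they split. In Section \ref{rigid.sec} we prove Theorem \ref{rigid.thm}, choosing auxiliary primes by the method of Schmidt \cite{Sch}.

\section{The local correspondence}\label{local.sec}

\subsection{Primes and characters}

Put $q=p^3$ and $\cG=\Gal(\Qb/\Q)$. Fix an embedding $\Qb\subset\Cp$, and let $\log$ be the $p$-adic logarithm. Homomorphisms of profinite groups and modules are continuous. Homology and cohomology have coefficients in $\F_p$ unless others are shown.

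Let $(K,S)$ be a $p$-pair, $G=G_{K,S}(p)$, and $\chi\colon G\to\Z_p^\times$ the cyclotomic character. A \emph{layer} is a finite extension $F$ of $K$ inside $K_S$, and we write $G_F=\Gal(K_S/F)$. By \cite[VIII \S3 and (10.4.8)]{NSW} there are exact sequences
\begin{gather}
0\to\cO_{F,S}^\times/p\to H^1(G_F,\mu_p)\to\Cl_S(F)[p]\to0,\label{H1.equ}\\
0\to\Cl_S(F)/p^k\to H^2(G_F,\mu_{p^k})\to\bigoplus_{w\in S(F)}\Br(F_w)[p^k]\to\Z/p^k\to0.\label{H2.equ}
\end{gather}
If $F$ is totally imaginary, then $\cd G_F\le2$ and $G_F$ has Euler characteristic $-[F:\Q]/2$.

Let $X$ be the set of nonarchimedean places of $K_S$ above $S$. It is a profinite $G$-space with finitely many orbits. Write $D_x$ for the stabilizer of $x\in X$, and call $x$ \emph{tame} if it does not divide $p$.

\begin{lem}\label{types.lem}
If $x$ is tame, then $D_x$ is the full local pro-$p$ Galois group $\Z_p\rtimes\Z_p$, where the action is faithful. If $x$ divides $p$, then an open subgroup of $D_x$ maps onto $\Z_p^3$.
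\end{lem}

\begin{proof}
The first assertion holds because $K_S$ contains $\mu_{p^\infty}$ and all $p$-power roots of $S$-units. For large $k$, the field $\Q(\mu_{p^k})$ has a $\Z_p^3$-extension, and this lies in $K_S$. The inertia group of the unique prime above $p$ is open in $\Z_p^3$, by finiteness of the class number.
\end{proof}

For a number field $F$ let $Y_F=\Hom(F,\Qb)$. Each $\tau\in Y_F$ induces a $p$-adic place of $F$. For $\beta\in F^\times$ and $m\in\Z^{Y_F}$ put
$$\log\beta=(\log\tau\beta)_{\tau\in Y_F},\qquad \beta^m=\prod_\tau\tau(\beta)^{m(\tau)}.$$
We shall often use the fact that an algebraic number which is a unit at $p$ has logarithm $0$ only if it is a root of unity.

Let $F$ be a layer and $\psi\in\Hom(G_F,\Cp)$. By class field theory, the restriction of $\psi$ to the units of $F\otimes\Q_p$ has the form $-a_\psi\cdot\log$ for a unique $a_\psi\in\Cp^{Y_F}$. The map $\psi\mapsto a_\psi$ is a bijection onto the orthogonal complement of $\log\cO_F^\times$. For $\beta\in F^\times$ prime to $p$, the reciprocity law reads
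\begin{equation}\label{rec.equ}
\sum_{w\nmid p}\ord_w(\beta)\,\psi(\Fr_w)=a_\psi\cdot\log\beta.
\end{equation}
If $\psi$ is unramified at the place induced by $\tau$, then $a_\psi(\tau)=0$.

\begin{lem}\label{units.lem}
Let $U\subseteq\Q^{Y_F}$ be a $\cG$-submodule and $c\in\cG$ a complex conjugation. Let $E(U)$ be the group of $u\in\cO_F^\times$ such that $u^m$ is a root of unity for every integral $m\in U$. Then $\cO_F^\times/E(U)$ has rank $\dim U^c$ or $\dim U^c-1$.
\end{lem}

\begin{proof}
Let $|\cdot|$ be an archimedean absolute value belonging to $c$. Send $u$ to the orthogonal projection of $(\ln|\tau u|)_\tau$ to $U\otimes\mathbb R$. The conjugates of $u^m$ are the numbers $u^{gm}$, $g\in\cG$, so this map has kernel $E(U)$ and discrete image. By Dirichlet's theorem the vectors $(\ln|\tau u|)_\tau$ span a hyperplane of $(\mathbb R^{Y_F})^c$.
\end{proof}

\subsection{Ranks of logarithms}

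Let $\cL\subset\Cp$ be the $\Q$-span of the logarithms of the algebraic numbers that are units in $\Cp$. A subspace of $\Cp^d$ is \emph{rational} if it is defined over $\Q$. The following is \cite[Th\'eor\`eme 2.1.p]{Wal}, in the form proved in \cite{Das}.

\begin{thm}[Waldschmidt--Masser]\label{WM.thm}
Let $\Gamma\subset\cL^d$ be a $\Q$-subspace of finite dimension $t$. Assume that $\dim_\Q(\Gamma\cap Z)\le\frac td\dim Z$ for every rational subspace $Z$. Then the $\Cp$-span of $\Gamma$ has dimension at least $dt/(d+t)$.
\end{thm}

\begin{cor}\label{WM.cor}
Let $\Gamma\subset\cL^d$ be a finite-dimensional $\Q$-subspace and $\theta>0$. There is a rational subspace $Z$ such that

\emph{(1)} $\dim_\Q\Gamma/(\Gamma\cap Z)\le\theta d$,

\emph{(2)} the span of $\Gamma\cap Z$ has codimension at most $d/(1+\theta)$ in $Z$.

\noindent In particular, for $\theta=d$ the subspace $Z$ lies in the span of $\Gamma$.
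\end{cor}

\begin{proof}
Construct rational subspaces $0=Z_0\subsetneq Z_1\subsetneq\dots\subsetneq Z_k=\Cp^d$, choosing each $Z_{i+1}$ so as to maximize
$$\theta_i=\frac{\dim_\Q(\Gamma\cap Z_{i+1})/(\Gamma\cap Z_i)}{\dim Z_{i+1}/Z_i}.$$
Then $\theta_0\ge\theta_1\ge\cdots$, and Theorem \ref{WM.thm} applies to the image of $\Gamma\cap Z_{i+1}$ in $Z_{i+1}/Z_i$. This image therefore spans a subspace of codimension at most $\dim(Z_{i+1}/Z_i)/(1+\theta_i)$. Take $Z=Z_j$, where $j$ is the number of indices with $\theta_i\ge\theta$.
\end{proof}

\subsection{Two auxiliary fields}

From now on $S$ is large. Fix a subset $\cP_0\subset\cP$ with $4096$ elements. We need a tower in which the degree grows while the $p$-adic completions stay the same. Extensions of $p$-power degree in which $p$ splits completely serve this purpose in \cite{Nef} as well.

\begin{lem}\label{tower.lem}
There are totally real Galois number fields $B_1\subset B_2\subset\cdots$ in $K_S$ in which $p$ splits completely, such that for every $\ell\ne p$ the number of primes of $B_n$ above $\ell$ tends to infinity.
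\end{lem}

\begin{proof}
Consider the maximal totally real pro-$p$ extension of $\Q$ unramified outside seven chosen primes of $\cP$. By Shafarevich's bound (see \cite[X \S7]{NSW}), its Galois group has $7$ generators and at most $8$ relations. The quotient $\Pi$ by the Frobenius at $p$ has $d\ge6$ generators and at most $d+2\le d^2/4$ relations. It is infinite by the Golod--Shafarevich theorem. Let the $B_n$ exhaust the corresponding extension.

This extension is unramified at $p$, so every open subgroup of $\Pi$ has finite abelianization. If the metacyclic decomposition group at $\ell$ were open, it would therefore be finite, which is absurd.
\end{proof}

\begin{lem}\label{F0.lem}
There is a Galois number field $F_0\subset K_S$, in which the primes of $\cP_0$ split completely, and there are complex conjugations $c_1,c_2\in\cG$ such that:

\emph{(1)} $c_1$ and $c_2$ generate a subgroup of $\Gal(F_0/\Q)$ of order at least $8$,

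\emph{(2)} every orbit of $c_1c_2$ on the $p$-adic places of $F_0$ has at least $4$ elements.
\end{lem}

\begin{proof}
The primes of $\cP\setminus\cP_0$ generate a free abelian group of rank $5904$. Its image in $\prod_{\ell\in\cP_0\cup\{p\}}\Q_\ell^\times/(\Q_\ell^\times)^q$ is generated by $4097$ elements. Hence the kernel contains an element $a$ in which some prime occurs with exponent prime to $p$.

Put $F_0=\Q(\mu_q,a^{1/q})$. Then $\Gal(F_0/\Q(\mu_q))=\langle s\rangle$ has order $q$ and acts freely on the $p$-adic places. A complex conjugation $c_2$ inverts $s$. Choose $c_1$ restricting to $sc_2s^{-1}$. Then $c_1c_2$ restricts to $s^2$, whose order is at least $4$.
\end{proof}

\subsection{Intersections of decomposition groups}

\begin{prop}\label{intersect.prop}
Let $x,y\in X$ be distinct. Then:

\emph{(1)} $D_x$ is the full local pro-$p$ Galois group,

\emph{(2)} $\chi$ is injective on $D_x\cap D_y$.
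\end{prop}

The proof requires an approximation lemma.

\begin{lem}\label{approx.lem}
Let $F\supseteq F_0$ be a layer on which $x\ne y$, and put $F_n=FB_n$. For large $n$, the image of $\cO_{F_n,S}^\times\otimes\Z_p$ in the pro-$p$ completion of $F_{n,x}^\times\times F_{n,y}^\times$ has finite index.
\end{lem}

\begin{proof}
Let $Y_0\subseteq Y_{F_n}$ be the set of embeddings inducing $x$ or $y$, and $d=|Y_0|$. Since $p$ splits completely in $B_n$, we have $d\le2[F:\Q]$. The class number is finite, and so are the pro-$p$ completions of the tame local unit groups. It therefore suffices to show that the vectors $(\log\tau u)_{\tau\in Y_0}$, $u\in\cO_{F_n}^\times$, span $\Cp^{Y_0}$.

Assume that they do not. By Corollary \ref{WM.cor} with $\theta=d$, there is a nonzero $m\in\Z^{Y_0}$ such that the group $\{u^m:u\in\cO_{F_n}^\times\}$ has rank at most $d^2$. Let $U\subseteq\Q^{Y_{F_n}}$ be the $\cG$-module generated by $m$. By Lemma \ref{units.lem}, $\dim U^c\le d^2+1$ for every complex conjugation $c$.

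If $c_1m=c_2m=-m$, the support of $m$ is stable under $c_1c_2$. By Lemma \ref{F0.lem}(2) it then induces at least four places, which is impossible. Hence $m_1=m+cm\ne0$ for some $c\in\{c_1,c_2\}$.

Let $\tilde F$ be the normal closure of $F$ and $H=\Gal(\tilde FB_n/\tilde F)$. As $B_n$ is totally real and Galois, $H$ commutes with $c$, so $hm_1\in U^c$ for all $h\in H$. The group $H$ acts freely on $Y_{F_n}$. Thus the supports of the vectors $hm_1$, each of size at most $2d$, cover at least $|H|$ points. It follows that $\dim U^c\ge|H|/2d$. This is a contradiction for large $n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{intersect.prop}]
Let $F$ be as in Lemma \ref{approx.lem} and $\kappa\in F_x^\times$. For suitable $n$ and $k$ there is an element $u\in\cO_{F_n,S}^\times\otimes\Z_p$ with components $\kappa^{p^k}$ at $x$ and $1$ at $y$.

(1) An $S$-unit close to $u$ equals $\kappa^{p^k}$ times a $p^{k+1}$-th power in $F_{n,x}$. Its $p^{k+1}$-th roots lie in $K_S$. Hence the union of the completions of the layers at $x$ contains $\kappa^{1/p}$. As $F$ and $\kappa$ are arbitrary, this union has no cyclic extension of degree $p$.

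(2) Assume that $1\ne g\in D_x\cap D_y$ and $\chi(g)=1$. By (1), $g$ has infinite order, so after replacing it by a power we may assume $g\in G_F$. Choose an open normal subgroup $N_0$ of $G_F$ with $g\notin N_0$, and replace $F$ by the fixed field of $\langle g\rangle N_0$. Then $g$ generates a nontrivial cyclic quotient of $G_F$, so we can choose $\kappa$ such that $g$ moves $\kappa^{1/p}$. The Kummer pairing $\langle g,\kappa\rangle\in\Z_p(1)$ is defined because $\chi(g)=1$, and it is nonzero.

Take $j$ with $g^{p^j}\in G_{F_n}$. Computed at $x$, the pairing $\langle g^{p^j},u\rangle$ equals $p^{j+k}\langle g,\kappa\rangle\ne0$. Computed at $y$, it is $0$. This is a contradiction.
\end{proof}

\subsection{The dualizing module}

Let $(L,T)$ be another $p$-pair and $\sigma\colon G\to G_{L,T}(p)$ an isomorphism, by which we identify the two groups. We write $X'$ and $\chi'$ for the objects attached to $(L,T)$, and $F'\subset L_T$ for the layer corresponding to a layer $F$. The Euler characteristic of a small open subgroup shows that $[F:\Q]=[F':\Q]$.

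\begin{prop}\label{local.prop}
There is a $G$-equivariant bijection $x\mapsto x'$ from $X$ onto $X'$, so that $D_x=D_{x'}$. It matches tame places with tame places, and $\log\chi=\log\chi'$.
\end{prop}

For a profinite set $W$, we regard $\Z_p[[W]]$ and $\F_p[[W]]$ as spaces of measures, and write $\delta_x$ for the Dirac measure at $x$. Let $J\subset\Z_p[[X]]$ and $J'\subset\Z_p[[X']]$ consist of the measures of total mass $0$. Put $\varepsilon=\chi/\chi'$, and let $G_0\lhd G$ be the open subgroup on which $\chi\equiv\chi'\equiv1\pmod q$.

Take the inverse limit of (\ref{H2.equ}) over $k$, and over $F$ with respect to corestriction. The class groups disappear, because $K_S$ contains the Hilbert $p$-class field of each layer. We obtain
$$\varprojlim_{F,k}H^2(G_F,\Z/p^k)\cong J(\chi^{-1}).$$
The left side depends only on $G$. Hence $J\cong J'(\varepsilon)$, and there are two exact sequences of $G$-modules
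\begin{equation}\label{two.equ}
0\to J\to\Z_p[[X]]\to\Z_p\to0,\qquad 0\to J\to\Z_p[[X']](\varepsilon)\to\Z_p(\varepsilon)\to0.
\end{equation}

\begin{lem}\label{vanish.lem}
$H^1(G_0,\Z_p[[X]](\varepsilon^{-1}))=0$.
\end{lem}

\begin{proof}
Class field theory gives exact sequences
$$\bigoplus_{w\in S(F)}F_w^\times/p\to G_F^{\rm ab}/p\to\Cl_S(F)/p\to0.$$
In the direct limit over $F$, the first term vanishes by Proposition \ref{intersect.prop}(1) and the third by the principal ideal theorem. So the groups $G_F^{\rm ab}/p$ have limit $0$ under transfer. By \cite[(3.4.6)]{NSW}, $G_0$ is a duality group of dimension $2$. That is, for finite $p$-primary modules $A$ the group $H^1(G_0,A)$ is dual to $H^1(G_0,\Hom(A,I))$, where
$$I=J(\chi^{-1})^\vee=\big(C(X,\Q_p/\Z_p)/\text{constants}\big)(\chi).$$
By passing to the limit and using Shapiro's lemma, it suffices to prove that $H^1(D,I(\varepsilon))=0$ for $D=D_x\cap G_0$ and each $x\in X$.

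Put $A_\infty=(\Q_p/\Z_p)(\chi\varepsilon)$, and let $y\ne x$. An element $g\in D\cap D_y$ fixes the nonzero element $\delta_x-\delta_y$ of $J\cong J'(\varepsilon)$. So $\varepsilon(g)^{-1}$ is an eigenvalue of $g$ on a permutation module of finite rank. It is thus a root of unity, and being congruent to $1$ modulo $q$, it equals $1$. By Proposition \ref{intersect.prop}(2), the group $D\cap D_y$ is therefore either trivial, or isomorphic to $\Z_p$ and acting nontrivially on $A_\infty$. In both cases $H^1(D\cap D_y,A_\infty)=0$.

The $D$-module $I(\varepsilon)$ is the union of the modules $C(W,A_\infty)$, where $W$ runs over the $D$-stable compact open subsets of $X\setminus\{x\}$. A class in $H^1(D,C(W,A_\infty))$ vanishes on every orbit $Dy$, by Shapiro's lemma. Hence it vanishes on a $D$-stable compact open neighborhood of every orbit. Since $W$ is a finite disjoint union of such sets, the class is zero.
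\end{proof}

\begin{lem}\label{measure.lem}
Let $H\le G_0$ be a closed subgroup that is not virtually procyclic. At most one point of $X$ has a finite $H$-orbit, and every $H$-invariant $\nu\in\F_p[[X]]$ is supported on this point. If there is no such point, then $\nu=0$.
\end{lem}

\begin{proof}
The first assertion follows from Proposition \ref{intersect.prop}(2). Let $W\subseteq X$ be compact open and contain no point with finite orbit. Its stabilizer $H_W$ is open in $H$ and fixes no point of $W$. By compactness, $W$ has a finite $H_W$-stable partition into open sets none of which is fixed. The orbits on this partition have size divisible by $p$, so $\nu(W)=0$.
\end{proof}

We can now prove Proposition \ref{local.prop}:

\begin{proof}
By Lemma \ref{vanish.lem} and (\ref{two.equ}), the inclusion $J\to\Z_p[[X]]$ extends to a $G_0$-homomorphism
$$\Phi\colon\Z_p[[X']](\varepsilon)\to\Z_p[[X]].$$
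It induces multiplication by some $e\in\Z_p$ from $\Z_p(\varepsilon)$ to $\Z_p$.

Let $z\in X'$. Modulo $p$, the measure $\Phi(\delta_z)$ has mass $e$ and is invariant under $D_z\cap G_0$. This group is not virtually procyclic, by Lemma \ref{types.lem}. If $p\mid e$, Lemma \ref{measure.lem} gives $\Phi(\delta_z)\equiv0$ for all $z$. This is impossible, since $\Phi$ is the identity on $J/pJ\ne0$. So $e$ is a unit. Consequently $\varepsilon=1$ on $G_0$, which gives $\log\chi=\log\chi'$, and $\Phi$ is an isomorphism.

By Lemma \ref{measure.lem} again, $\Phi(\delta_z)\equiv e\delta_{f(z)}$, where $f(z)$ is the unique point of $X$ fixed by an open subgroup of $D_z$. This description shows that $f\colon X'\to X$ is $G$-equivariant, hence continuous. It is bijective because $\Phi$ is bijective modulo $p$. Finally, Lemma \ref{types.lem} distinguishes the tame places by their decomposition groups.
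\end{proof}

\section{Reconstruction of the field}\label{field.sec}

We keep the isomorphism $\sigma$. For every layer $F$, Proposition \ref{local.prop} gives a bijection $w\mapsto w'$ between the finite primes of $F$ above $S$ and those of $F'$ above $T$. A character $\psi\in\Hom(G_F,\Cp)$ can be viewed over either field, and so has two coefficient vectors $a_\psi\in\Cp^{Y_F}$ and $a'_\psi\in\Cp^{Y_{F'}}$. On a tame decomposition group every such character is a multiple of $\log\chi=\log\chi'$. Hence for tame $w$ above $S$,
\begin{equation}\label{frob.equ}
\frac{\psi(\Fr_w)}{\log Nw}=\frac{\psi(\Fr_{w'})}{\log Nw'}.
\end{equation}

\subsection{Residue characteristics}

\begin{prop}\label{char.prop}
If a prime $v$ of $K$ divides $\ell\in\cP$, then $v'$ divides $\ell$.
\end{prop}

\begin{proof}
Let $\ell'\ne p$ be the residue characteristic of $v'$. Put $C=B_n(\mu_q)$ and $F=KC$. The field $C$ is a CM field, Galois over $\Q$. Complex conjugation fixes each $p$-adic place of $C$, since $C/B_n$ is totally ramified there. It moves each prime above $\ell$, since $\ell\equiv1\pmod q$.

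Let $h$ be the class number of $C$. For an ideal $\mathfrak a$ with $\mathfrak a^h=(\alpha)$, put $\eta(\mathfrak a)=h^{-1}\log(\alpha/\bar\alpha)$. This is well defined, and it vanishes if $\bar{\mathfrak a}=\mathfrak a$. Let $\mathfrak p$ be the place given by $C\subset\Cp$. For an id\`ele $z$ with associated ideal $(z)$, put
$$\psi(z)=\eta((z))-\log(z_{\mathfrak p}/\bar z_{\mathfrak p}).$$
This defines a $\Cp$-valued Galois character of $C$. It satisfies $\psi(\Fr_\lambda)=\eta(\lambda)$ for $\lambda\nmid p$, and it is trivial on the decomposition group of every $p$-adic place other than $\mathfrak p$.

Restrict $\psi$ to $G_F$. It is then trivial at all but at most $[K:\Q]$ of the $p$-adic places of $F$. The local degrees of $F/K$ at $p$ are at most $q$. By Proposition \ref{local.prop}, the same two statements hold for $F'/L$. Thus the support $Y_0$ of $a'_\psi$ has at most $q[K:\Q]^2$ elements, whatever $n$ is.

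The primes $\lambda$ of $C$ lying below a prime of $F$ above $v$ form an orbit of $\Gal(F/K)$, which has index at most $[K:\Q]$ in $\Gal(C/\Q)$. By Lemma \ref{tower.lem}, their number tends to infinity with $n$. Let $\Lambda$ be a maximal set of such primes containing no pair $\lambda,\bar\lambda$. For $\lambda\in\Lambda$ choose a prime $w$ of $F$ above $v$ and $\lambda$, and a generator $\beta_\lambda\in F'$ of a positive power of $w'$. By (\ref{rec.equ}) and (\ref{frob.equ}),
$$a'_\psi\cdot\log\beta_\lambda=\frac{\log\ell'}{\log\ell}\;r_\lambda\,\eta(\lambda)\qquad\text{for some }r_\lambda\in\Q^\times.$$
So, with $d=|Y_0|+1$, the points
$$\big((\log\tau\beta_\lambda)_{\tau\in Y_0},\ r_\lambda\eta(\lambda)\big)\in\cL^d,\qquad\lambda\in\Lambda,$$
lie in a hyperplane that does not contain the last basis vector. Their last coordinates are linearly independent over $\Q$.

Take $n$ so large that $|\Lambda|>d^2$. By Corollary \ref{WM.cor} with $\theta=d$, a nontrivial integral combination of these points lies in a rational subspace $Z$ of the hyperplane. Some integral linear form vanishes on $Z$ and has nonzero last coefficient. This yields a relation $\alpha^k=\zeta\beta^m$ with $k\ne0$. Here $\zeta$ is a root of unity, $\beta\in F'$ is a unit away from $\ell'$, and $\alpha\in C$ has nonzero valuation at a prime above $\ell$. Hence $\ell'=\ell$.
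\end{proof}

\subsection{Split extensions}

Let $\Omega$ be the largest subextension of $K_S/K$ in which the primes above $\cP_0$ split completely. Let $\Omega'\subseteq L_T$ be the corresponding field.

\begin{prop}\label{split.prop}
There is a field isomorphism $\varphi\colon\Omega\to\Omega'$ with $\varphi g=\sigma(g)\varphi$ for all $g\in G$. In particular $\varphi(K)=L$.
\end{prop}

Let $F$ be a layer, Galois over $K$, with $F_0\subseteq F\subseteq\Omega$. Put $n=[F:\Q]$, $Y=Y_F$ and $Y'=Y_{F'}$. Each $\ell\in\cP_0$ splits completely in $F$. By Proposition \ref{char.prop}, the field $F'$ of degree $n$ has $n$ primes above $\ell$. So $\ell$ splits completely in $F'$, and $T$ contains all primes of $L$ above $\ell$.

For a place $\lambda$ of $\Qb$ above $\ell$, the map $\tau\mapsto\tau^{-1}\lambda$ identifies $Y$ with the set of primes of $F$ above $\ell$, and similarly for $Y'$. Thus $w\mapsto w'$ becomes a bijection $f_\lambda\colon Y\to Y'$. It satisfies
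\begin{equation}\label{equiv.equ}
f_{g\lambda}(g\tau)=gf_\lambda(\tau),\qquad f_\lambda(\tau\delta)=f_\lambda(\tau)\sigma(\delta)
\end{equation}
for $g\in\cG$ and $\delta\in\Gal(F/K)$.

\begin{lem}\label{agree.lem}
There is an $\ell\in\cP_0$ such that for any two places $\lambda,\nu$ above $\ell$, the maps $f_\lambda$ and $f_\nu$ agree at more than $n/2$ points.
\end{lem}

\begin{proof}
Let $h$ be the product of the class numbers of $F$ and $F'$. For each prime $w$ of $F$ above $\cP_0$, write $w^h=(\beta_w)$ and $w'^h=(\beta'_w)$, and put
$$z_w=(\log\beta_w,\log\beta'_w)\in\cL^{Y\sqcup Y'}.$$
These points form a basis of a $\Q$-space $\Gamma$ of dimension $4096n$. Since $Nw=Nw'$, formulas (\ref{rec.equ}) and (\ref{frob.equ}) show that all the vectors $(a_\psi,-a'_\psi)$ are orthogonal to $\Gamma$.

Apply Corollary \ref{WM.cor} with $d=2n$ and $\theta=64$, and put $\Gamma_0=\Gamma\cap Z$. Then $\Gamma_0$ has codimension at most $128n$ in $\Gamma$. Let $M\subseteq\Q^{Y\sqcup Y'}$ be the space of rational vectors orthogonal to $\Gamma_0$. It contains the rational vectors orthogonal to $Z$, so
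\begin{equation}\label{codim.equ}
M\otimes\Cp\text{ has codimension at most }2n/65\text{ in }\Gamma_0^\perp.
\end{equation}
An integral vector $m$ is orthogonal to $\sum k_wz_w$, where $k_w\in\Z$, if and only if
\begin{equation}\label{root.equ}
\Big(\prod_w\beta_w^{k_w}\Big)^{m|_Y}\Big(\prod_w(\beta'_w)^{k_w}\Big)^{m|_{Y'}}\text{ is a root of unity}.
\end{equation}
In particular, $M$ is $\cG$-stable.

We first bound $\dim M$ from below. Let $U\subseteq\Q^Y$ be the orthogonal complement of the projection of $M$ to $\Q^Y$, and let $c$ be a complex conjugation. By Lemma \ref{units.lem}, the characters $\psi$ with $a_\psi\in U\otimes\Cp$ form a space of dimension at least $\dim U-\dim U^c$. For such $\psi\ne0$, the vector $(a_\psi,-a'_\psi)$ lies in $\Gamma_0^\perp$ but not in $M\otimes\Cp$. Hence $\dim U-\dim U^c\le2n/65$ by (\ref{codim.equ}). By Lemma \ref{F0.lem}(1), the group $\langle c_1,c_2\rangle$ has at most $n/8$ orbits on $Y$. Therefore
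$$\dim U\le\frac n8+\frac{4n}{65}<\frac{3n}{16},\qquad\text{so}\qquad\dim M>\frac{13n}{16}.$$

Now write $\Gamma$ as the direct sum of the $n$-dimensional spaces $\Gamma_\ell$ spanned by the $z_w$ with $w\mid\ell$. For some $\ell\in\cP_0$, the projection of $\Gamma_0$ to $\Gamma_\ell$ has codimension at most $128n/4096=n/32$. Let $\lambda$ lie above this $\ell$. Taking the valuation of (\ref{root.equ}) at $\lambda$ gives
$$\sum_{\tau\in Y}k_{\tau^{-1}\lambda}\big(m(\tau)+m(f_\lambda\tau)\big)=0\qquad\Big(m\in M,\ \sum k_wz_w\in\Gamma_0\Big).$$
Hence the subspace $M_\lambda$ of those $m\in M$ with $m(f_\lambda\tau)=-m(\tau)$ for all $\tau$ has codimension at most $n/32$ in $M$.

It follows that $\dim(M_\lambda\cap M_\nu)>3n/4$. Restriction to $Y$ embeds $M_\lambda\cap M_\nu$ in the space of functions invariant under the permutation $f_\lambda^{-1}f_\nu$. So this permutation has more than $3n/4$ cycles, and hence more than $n/2$ fixed points.
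\end{proof}

We now correct $f_\lambda$ by a majority vote, as in \cite{BLR}.

\begin{proof}[Proof of Proposition \ref{split.prop}]
Let $F$ be as above, $\ell$ as in Lemma \ref{agree.lem}, and fix $\lambda\mid\ell$. Let $\omega(\tau,\tau')$ be the Haar measure of the set of $g\in\cG$ with $f_{g\lambda}(\tau)=\tau'$. By (\ref{equiv.equ}), $\omega$ is invariant under $\cG$, and $\omega(\tau\delta,\tau'\sigma(\delta))=\omega(\tau,\tau')$. The lemma gives $\sum_{\tau,\tau'}\omega(\tau,\tau')^2>n/2$. As $\cG$ is transitive on $Y$, for every $\tau$ we have
$$\sum_{\tau'}\omega(\tau,\tau')^2>\tfrac12,\qquad\sum_{\tau'}\omega(\tau,\tau')=1.$$
So there is a unique $f(\tau)\in Y'$ with $\omega(\tau,f(\tau))>\frac12$.

The map $f\colon Y\to Y'$ is $\cG$-equivariant, hence bijective. Therefore $f(\tau)=\tau\varphi_F^{-1}$ for an isomorphism $\varphi_F\colon F\to F'$. The identity $f(\tau\delta)=f(\tau)\sigma(\delta)$ says that $\varphi_F\delta=\sigma(\delta)\varphi_F$.

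The isomorphisms $F\to F'$ with this property form a nonempty finite set, and these sets form an inverse system. The fields $F$ exhaust $\Omega$, so any element of the inverse limit is as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{field.thm}]
Proposition \ref{split.prop} gives an isomorphism $\varphi\colon K\to L$. Assume the condition on ray classes, and put $\fm_0=\prod_{\ell\in\cP_0}\ell$. We know that $T$ contains all places above $p$, $\infty$ and $\cP_0$.

Let $v$ be any other place in $S$. There is a prime $v_1\ne v$ of $S$ in the ray class of $v$ modulo $\fm_0$. Write $vv_1^{-1}=(u)$ with $u\equiv1\pmod{\fm_0}$. Then $K(u^{1/p})$ lies in $\Omega$ and is ramified at $v$. So $\varphi(v)$ ramifies in $\Omega'$, and $\varphi(v)\in T$.

Thus $\varphi(S)\subseteq T$. By Proposition \ref{local.prop}, $S$ and $T$ contain the same number of finite primes, so $\varphi(S)=T$.
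\end{proof}

\begin{exam}\label{small.exam}
Let $p=2$, let $K$ be $\Q(\sqrt{-1})$ or $\Q(\sqrt{-2})$, and let $S$ consist of the places above $2$ and $\infty$. Both fields have class number one and a single prime above $2$. By (\ref{H1.equ}) and (\ref{H2.equ}), $\dim H^1(G)=2$ and $H^2(G)=0$. So in both cases $G$ is a free pro-$2$ group of rank two, and Theorem \ref{field.thm} fails without a lower bound on $S$.
\end{exam}

\section{Rigid sets of primes}\label{rigid.sec}

\subsection{The construction}

We identify $\mu_p$ with $\F_p$. We shall use the cup product criterion of Labute and Schmidt (see \cite{Sch}). For $p=2$ it is due to Labute--Min\'a\v c \cite{LM} and Forr\'e \cite{For}, and \cite{Gar} gives a proof for all $p$.

\begin{thm}\label{mild.thm}
Let $H$ be a finitely presented pro-$p$ group with $H^2(H)\ne0$. Assume that $H^1(H)=U\oplus V$, where $V\cup V=0$ and $U\cup V=H^2(H)$. Then $\cd H=2$.
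\end{thm}

Let $\Sigma$ be a large set of places containing the finite set prescribed in Theorem \ref{rigid.thm}. Let $\fm$ be a modulus with support $\Sigma$ such that every $u\equiv1\pmod\fm$ is a $p$-th power in $K_v$ for all $v\in\Sigma$. Choose a set $A_1$ consisting of three primes from each ray class modulo $\fm$, and fix $a_0\in A_1$ in the trivial class. Write $a_0=(u_{a_0})$ with $u_{a_0}\equiv1\pmod\fm$. For every other $a\in A_1$, choose $a^*\in A_1\setminus\{a,a_0\}$ in the class of $a$, and write $a(a^*)^{-1}=(u_a)$ with $u_a\equiv1\pmod\fm$.

Every ray class contains infinitely many primes. So we can choose successively, for $a\in A_1\setminus\{a_0\}$, new principal primes $b_a=(\pi_a)$ such that:

(1) $\pi_a\equiv1\pmod\fm$,

(2) $\pi_a$ is not a $p$-th power modulo $a$, nor modulo $a_0$,

(3) $\pi_a\equiv1$ modulo the other primes of $A_1$ and the primes $b_{a'}$ already chosen.

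\noindent Let $A$ consist of $A_1$ and the primes $b_a$, and put $S=\Sigma\cup A$. Then $S$ satisfies both conditions of Theorem \ref{field.thm}, and $\Cl_S(K)=0$.

Let $X_\Sigma$ and $X_A$ be the sets of all places of $K_S$ above $\Sigma$ and $A$. Thus $X_\Sigma$ includes the archimedean places. Let $N\lhd G$ be the closed subgroup generated by the $D_x$, $x\in X_\Sigma$, and put $\Gb=G/N$. By (\ref{H2.equ}), the kernel of $H^2(G)\to\bigoplus_{v\in\Sigma}H^2(K_v)$ is the space $H^2_A$ of vectors in $\F_p^A$ with sum zero.

\begin{lem}\label{cd.lem}
The map $H^1(G)\to\bigoplus_{v\in\Sigma}H^1(K_v)$ is onto. Inflation identifies $H^2(\Gb)$ with $H^2_A$, and $\cd\Gb=2$.
\end{lem}

\begin{proof}
By weak approximation, any family of local classes at $\Sigma$ comes from some $\gamma\in K^\times$. Since $A_1$ meets every ray class, multiplying $\gamma$ by an element congruent to $1$ modulo $\fm$ turns it into an $S$-unit. This proves the first assertion.

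As $H^1(N)^G$ injects into $\bigoplus_{v\in\Sigma}H^1(K_v)$, it follows that $H^1(G)\to H^1(N)^G$ is onto. Hence $H^2(\Gb)$ injects into $H^2(G)$, and its image lies in $H^2_A$.

The elements $u_a$ and $\pi_a$ define classes in $H^1(\Gb)$. Let $V$ be the span of the $\pi_a$. By (1) and (3), each product $\pi_a\cup\pi_{a'}$ has at most one nontrivial local symbol. By the product formula it has none, so $V\cup V=0$.

Similarly, $u_a\cup\pi_a$ is nontrivial exactly at $a$ and $b_a$, and $u_{a_0}\cup\pi_a$ is nontrivial exactly at $a_0$ and $b_a$. These pairs are the edges of a spanning tree on $A$, so the products span $H^2_A$. Thus $H^2(\Gb)=H^2_A$, and Theorem \ref{mild.thm} applies with $U$ any complement of $V$.
\end{proof}

\begin{lem}\label{normalizer.lem}
For $x\in X_A$, the group $D_x$ maps isomorphically onto a self-normalizing subgroup of $\Gb$. If $x,y\in X_A$ and $D_x$, $D_y$ have the same image, then $y\in Nx$.
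\end{lem}

\begin{proof}
Let $x$ lie above $a$. The restriction $H^2(\Gb)\to H^2(D_x)=\F_p$ is the $a$-th coordinate on $H^2_A$, so it is onto. The group $\Gb$ is torsion-free, and every proper torsion-free quotient of $D_x=\Z_p\rtimes\Z_p$ is procyclic and has $H^2=0$. So $D_x$ maps isomorphically onto its image $D$.

Assume that $g\in\Gb\setminus D$ normalizes $D$, and put $D_1=\langle D,g\rangle$. If $D_1/D$ is infinite, then $\cd D_1=3$ by \cite[(3.3.8)]{NSW}, which is impossible. Otherwise the corestriction $H^2(D)\to H^2(D_1)$ is onto by \cite[(3.3.11)]{NSW}, hence bijective. Its composite with restriction is zero, so the restriction $H^2(D_1)\to H^2(D)$ is zero. This contradicts the surjectivity above.

If $D_y$ also has image $D$, then the two coordinate functions on $H^2_A$ have the same kernel. As $|A|\ge3$, the place $y$ lies above $a$ as well. So $y=gx$, where the image of $g$ normalizes $D$, and $g\in ND_x$.
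\end{proof}

\subsection{Automorphisms}

Theorem \ref{rigid.thm} will follow from:

\begin{prop}\label{inner.prop}
An automorphism of $G$ that induces the identity on $\Gb$ is inner.
\end{prop}

Let $J_\Sigma\subset\F_p[[X_\Sigma]]$ and $J_A\subset\F_p[[X_A]]$ consist of the measures of mass zero. Put $\overline J=\ker(\F_p[[X_\Sigma/N]]\to\F_p)$, and note that $\F_p[[X_\Sigma/N]]\cong\F_p[[\Gb]]^\Sigma$. All modules below are countably based profinite $\F_p$-modules, and tensor products are completed. Call a $G$-module $M$ \emph{good} if $\Hom_G(J_A,M)=0$. The proof of Proposition \ref{inner.prop} requires three lemmas.

\begin{lem}\label{free.lem}
$J_\Sigma$ is a free $\F_p[[N]]$-module, and $(J_\Sigma)_N=\overline J$.
\end{lem}

\begin{proof}
Since the stabilizers generate $N$, the map $H_1(N,\F_p[[X_\Sigma]])\to H_1(N)$ is onto. Hence $(J_\Sigma)_N=\overline J$. The Hochschild--Serre spectral sequence now gives an exact sequence
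$$H_2(\Gb,\overline J)\to H_1(N,J_\Sigma)_{\Gb}\to H_1(G,J_\Sigma)\to H_1(\Gb,\overline J)\to0.$$
By Lemma \ref{cd.lem}, the first term is $H_3(\Gb)=0$, and the last is $H_2(\Gb)$, of dimension $|A|-1$. The same lemma shows that $H_1(G,\F_p[[X_\Sigma]])\to H_1(G)$ is injective. So $H_1(G,J_\Sigma)$ is the cokernel of $H_2(G,\F_p[[X_\Sigma]])\to H_2(G)$. This cokernel is dual to $H^2_A$ and also has dimension $|A|-1$.

Hence $H_1(N,J_\Sigma)_{\Gb}=0$. By Nakayama's lemma $H_1(N,J_\Sigma)=0$, which means that $J_\Sigma$ is free over the local ring $\F_p[[N]]$.
\end{proof}

\begin{lem}\label{good.lem}
The module $\F_p[[\Gb]]$ is good.
\end{lem}

\begin{proof}
Let $f\colon J_A\to\F_p[[\Gb]]$ be a $G$-homomorphism, and fix $x_0\in X_A$. The cocycle $\xi(g)=f(\delta_{gx_0}-\delta_{x_0})$ restricts on each $D_x$, $x\in X_A$, to the coboundary of $f(\delta_{x_0}-\delta_x)$. As $D_x$ has infinite image in $\Gb$, it fixes no nonzero element of $\F_p[[\Gb]]$. So if $\xi$ is the coboundary of $m$, then $f(\delta_{x_0}-\delta_x)=m$ for all $x$, whence $m=0$ and $f=0$. It remains to show that the class of $\xi$ vanishes.

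By Shapiro's lemma, this class is a system of classes $\xi_F\in H^1(G_F)$, compatible under corestriction. Here $F$ runs over the Galois layers fixed by $N$, and each $\xi_F$ is locally trivial above $A$.

By Lemma \ref{free.lem}, the map $H_1(N,\F_p[[X_\Sigma]])\to H_1(N)$ is injective. Dually, for every $\eta\in\bigoplus_{w\in\Sigma(F)}H^1(F_w)$ there are a larger such layer $F_1$ and a class $\tilde\eta\in H^1(G_{F_1})$ whose components above $\Sigma$ are the restrictions of $\eta$. The product formula for $\xi_{F_1}\cup\tilde\eta$, together with the projection formula, gives
$$\sum_{w\in\Sigma(F)}\operatorname{inv}_w(\xi_F\cup\eta_w)=0.$$
By local duality, $\xi_F$ is trivial above $\Sigma$ too. So every $\xi_F$ is a character of $\Cl_S(F)$.

The maximal abelian unramified $p$-extension $F_2$ of $F$ in which $S$ splits completely is again fixed by $N$. Now $\xi_F$ is the composite of $\xi_{F_2}$ with the transfer, and this is zero by the principal ideal theorem.
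\end{proof}

\begin{lem}\label{H1good.lem}
If $R\le N$ is a closed normal subgroup of $G$, then $H_1(R)=R/R^p[R,R]$ is good.
\end{lem}

\begin{proof}
Closed submodules of good modules are good. So is any module that has a descending chain of closed submodules with good quotients and zero intersection. Every module over a pro-$p$ group has such a chain with trivial quotients of dimension at most one. Hence $M_1\otimes M$ is good whenever $M$ is. By Lemma \ref{good.lem}, it also follows that $\overline J$ is good, and that $\Ind_N^GM_1$ is good for every $N$-module $M_1$.

By Lemma \ref{free.lem} there is an exact sequence of $G$-modules
$$0\to H_1(R,\F_p[[X_\Sigma]])\to H_1(R)\to(J_\Sigma)_R.$$
The stabilizers of $X_\Sigma$ lie in $N$, so $\F_p[[X_\Sigma]]=\Ind_N^GM_1$ for an $N$-module $M_1$. Thus the first term is $\Ind_N^GH_1(R,M_1)$, which is good.

The last term is free over $\F_p[[N/R]]$. Filter it by the closed powers of the augmentation ideal $\mathfrak I$ of this ring. By freeness, the quotients are the $G$-modules $(\mathfrak I^k/\mathfrak I^{k+1})\otimes\overline J$, and these are good. Hence $H_1(R)$ is good.
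\end{proof}

\begin{proof}[Proof of Proposition \ref{inner.prop}]
Let $\sigma$ be such an automorphism, and choose $x_a\in X_A$ above each $a\in A$. By Proposition \ref{local.prop}, $\sigma(D_{x_a})=D_y$ for some $y\in X$. The groups $D_y$ and $D_{x_a}$ have the same nontrivial image in $\Gb$, so $y\in X_A$. By Lemma \ref{normalizer.lem}, $y=h_ax_a$ with $h_a\in N$. Since $D_{x_a}\cap N=1$, we get
$$\sigma(d)=h_adh_a^{-1}\qquad(d\in D_{x_a}).$$
After composing $\sigma$ with conjugation by $h_{a_0}^{-1}$, we may assume $h_{a_0}=1$.

Let $R\le N$ be the closed normal subgroup of $G$ generated by the $h_a$ and all the elements $\sigma(g)g^{-1}$. Denote their classes in $H_1(R)$ by $\bar h_a$ and $\xi(g)$. Then $\xi$ is a cocycle, and $\xi(d)=\bar h_a-d\bar h_a$ for $d\in D_{x_a}$. Therefore
$$f(gx_a)=\xi(g)+g\bar h_a$$
is a well defined continuous map $X_A\to H_1(R)$, and it satisfies $f(gx)=\xi(g)+gf(x)$. Its linear extension restricts to a $G$-homomorphism on $J_A$, which is zero by Lemma \ref{H1good.lem}.

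So $f$ is constant, equal to $f(x_{a_0})=0$. Hence all $\bar h_a$ and all $\xi(g)$ vanish. As these generate the $G$-module $H_1(R)$, we conclude that $R=1$, that is, $\sigma$ is the identity.
\end{proof}

We can now prove Theorem \ref{rigid.thm}:

\begin{proof}
Take the set $S$ constructed above. Let $\varphi\colon\Omega\to\Omega'$ be given by Proposition \ref{split.prop}. By the proof of Theorem \ref{field.thm}, $\varphi(K)=L$ and $\varphi(S)=T$, so $\varphi$ extends to an isomorphism $K_S\to L_T$. The automorphism $g\mapsto\varphi^{-1}\sigma(g)\varphi$ of $G$ induces the identity on $\Gal(\Omega/K)$, and hence on its quotient $\Gb$. It is inner by Proposition \ref{inner.prop}. Composing $\varphi$ with an element of $G$ proves existence.

For uniqueness, let $\rho$ be an automorphism of $K_S$ that preserves $K$ and commutes with $G$. Let $x\in X$ lie above some $\ell\in\cP$. Then $\rho x\in X$ and $D_{\rho x}=D_x$, so $\rho x=x$ by Proposition \ref{intersect.prop}(2). Since $\ell$ splits completely in $K$, the automorphism $\rho$ is trivial on $K$. Thus $\rho$ lies in the center of $D_x$, which is trivial by Lemma \ref{types.lem}.
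\end{proof}

\end{document}
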